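\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=16cm,hmarginratio=1:1]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bs}{\mathbf s}
\newcommand{\ex}{\mathrm{ex}}

\begin{document}

\title{Legendrian Invariance of Cluster Structures on Braid Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A braid variety of type \(A\) is a moduli space of sheaves attached to a
Legendrian link. We prove that its cluster structure depends only on
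this link. Every Legendrian isotopy between braid closures identifies
the cluster tori, the cluster variables up to units, and the quivers up
to reversing connected components. More generally, every graded
decomposable Lagrangian cobordism induces a cluster localization. In
particular, the chart of every graded decomposable filling is a cluster
chart. The proof attaches a torus to an arbitrary front of the link and
shows that each elementary move changes it by at most one mutation. As
an application, we prove the mutation equivalence conjectured by Fomin,
Pylyavskyy, Shustin, and Thurston for malleable morsifications of
irreducible plane curve singularities and of the singularities
\(x^a+y^b\).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let \(G=\mathrm{SL}_n\), and let \(\beta=(i_1,\ldots,i_r)\) be a
positive braid word. A point of the braid variety \(X(\beta)\) is a
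chain of complete flags with fixed ends, whose \(k\)-th step changes
only the subspace of dimension \(i_k\). Appending letters that lengthen
the Demazure product \(\delta(\beta)\) changes neither this variety nor
its seeds. We therefore always assume \(\delta(\beta)=w_0\).

The ring \(\CC[X(\beta)]\) is a cluster algebra in the sense of Fomin
and Zelevinsky \cite{FZ}. This was proved with Demazure weaves in
\cite{CGGLSS} and with Deodhar geometry in \cite{GLSBS,GLSB}. Bi
\cite{Bi} constructed a monoidal categorification of its quantization
by a category \(\mathscr D_{\mathbb D}(\beta)\) of modules over a
quantum affine algebra. All these constructions start from the word
\(\beta\), and their invariance is checked on moves between positive
braid words.

The variety itself has a stronger invariance. It is a moduli space of
constructible sheaves with singular support on a Legendrian link
\(\Lambda(\beta)\subset\mathbb R^3\); see \cite{STZ,CGGS}. Every
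Legendrian isotopy therefore induces an isomorphism of such moduli
spaces, and every exact Lagrangian filling gives an open torus
\cite{EHK,STWZ}. Two basic questions follow. Do these isomorphisms
preserve the cluster structure? Are these tori cluster tori?

Positive answers are known for special isotopies and fillings. Gao,
Shen, and Weng \cite{GSW} treated \emph{admissible} cobordisms, which
are composed of braid moves, cyclic rotations, minima, and saddles at
crossings of a positive braid. The fillings given by Demazure weaves
and by grid plabic graphs were treated in \cite{CGGLSS,CW}, and
particular Legendrian loops in \cite{Hughes}. In the opposite
direction, Casals and Gao \cite{CG} realized every seed of a rainbow
closure by a filling. A general isotopy, however, passes through fronts
with extra cusps and with crossings of all degrees. No seed was attached
to such a front, and, to our knowledge, both questions remained open for
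general isotopies and for general decomposable fillings.

In this paper we attach a seed to every such front. This answers the
first question, and it answers the second for all graded decomposable
fillings.

\subsection{Main results}

All Legendrian links carry an integer-valued Maslov potential, and all
isotopies and cobordisms respect it. For a front \(F\) with base points,
\(\fM(F)\) denotes the moduli space of decorated sheaves of
Section~\ref{sec:fronts}. It is stratified by the graded normal rulings
of \(F\). An additional base point multiplies \(\fM(F)\) by \(\Gm\),
which we regard as an isolated frozen variable.

\subsubsection{Cluster structures and Lagrangian cobordisms}

Recall that a cobordism is \emph{decomposable} if it is built from
arbitrary Legendrian isotopies, minima, and saddles. Our main result
describes every link lying below a braid closure.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro-main}
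Let \(\Lambda\) admit a decomposable cobordism to \(\Lambda(\beta)\),
and let \(F\) be any front of \(\Lambda\), with sufficiently many base
points. Suppose that \(\fM(F)\) is nonempty. Then, up to torus factors,
\(\fM(F)\) is the open subset of \(X(\beta)\) on which certain variables
of one seed are invertible. The open ruling stratum of \(F\) is the
cluster torus of that seed. In particular, \(\fM(F)\) is the spectrum of
an upper cluster algebra.
\end{theorem}

Let \(Q(\beta)\) be the mutable part of the quiver of the right
inductive weave of \(\beta\). We say that two quivers agree \emph{up to
reversal} if they agree after all arrows in some connected components
are reversed. In the next theorem the two braids may have different
numbers of strands.

\begin{theorem}[Theorem~\ref{thm:cobordism}]\label{thm:intro-invariance}
A Legendrian isotopy from \(\Lambda(\beta')\) to \(\Lambda(\beta)\)
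induces an isomorphism
\[
 X(\beta')\times\Gm^a\xrightarrow{\ \sim\ }X(\beta)\times\Gm^b
\]
that identifies the cluster tori and, up to units, the cluster
variables. The quivers \(Q(\beta')\) and \(Q(\beta)\) are mutation
equivalent up to reversal.

More generally, a decomposable cobordism from \(\Lambda(\beta')\) to
\(\Lambda(\beta)\) induces a cluster localization. In that case
\(Q(\beta')\) is, up to reversal, a full subquiver of a quiver mutation
equivalent to \(Q(\beta)\).
\end{theorem}

In particular, every Legendrian loop permutes the cluster tori. Taking
the lower end of the cobordism to be empty gives the following.

\begin{theorem}[Corollary~\ref{cor:filling}]\label{thm:intro-filling}
The chart of every decomposable filling of \(\Lambda(\beta)\) is a
cluster torus of \(X(\beta)\). Consequently, every such filling
determines a monoidal seed in \(\mathscr D_{\mathbb D}(\beta)\).
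\end{theorem}

\subsubsection{Morsifications of plane curve singularities}

A real morsification of a plane curve singularity determines a divide,
and hence a quiver, defined up to reversing all arrows. Fomin,
Pylyavskyy, Shustin, and Thurston \cite{FPST} conjectured that two such
quivers are mutation equivalent exactly when the singularities have the
same complex topological type. They also conjectured that the divide of
every morsification is \emph{malleable}. For malleable divides they
proved mutation equivalence under the further hypothesis that the two
associated braids are isotopic through positive braids. We remove this
hypothesis for the following singularities.

\begin{theorem}[Theorem~\ref{thm:FPST}]\label{thm:intro-FPST}
Consider two real plane curve singularities of the same complex
topological type, which is either irreducible or that of \(x^a+y^b\).
Then the quivers of any two malleable real morsifications of them are
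mutation equivalent.
\end{theorem}

The proof of Theorem~\ref{thm:intro-main} has three steps. First,
Section~\ref{sec:cluster} shows that an open torus is a cluster torus
as soon as it shares all but one of its boundary divisors with a cluster
torus. Second, Section~\ref{sec:tori} shows that every ruling stratum is
irreducible, and that a ruling with the maximal number of switches gives
an open torus. Third, at most two rulings have prescribed behavior
outside the support of an elementary move (Lemma~\ref{lem:two}). A move
can therefore exchange at most one boundary divisor. These steps are
combined in Section~\ref{sec:invariance}, and the application is given
in Section~\ref{sec:morsifications}. Sections~\ref{sec:fronts}
and~\ref{sec:braid} fix the conventions on fronts, sheaves, and braid
varieties.

Several ingredients are known. The ruling decomposition is due to Henry
and Rutherford \cite{HR}; see also \cite{STZ}, and \cite{ACHLLW} for its
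relation to weaves on positive braids. Its coordinates are the Bruhat
numbers of Pushkar and Temkin \cite{PT}. The idea of reading cluster
variables off the boundary divisors of a Deodhar torus, and of following
them through local moves, comes from \cite{GLSBS,GLSB}. What is new here
is the treatment of arbitrary fronts, for which no seed is known in
advance.

We do not treat non-decomposable fillings, and we do not determine the
reversal signs in Theorem~\ref{thm:intro-invariance}. Nor do we settle
the algebraic counterpart of Theorem~\ref{thm:intro-filling}, namely the
conjecture that every real simple module is a cluster monomial. In the
conjecture of \cite{FPST}, only the implication stated above is
considered.

\section{Cluster algebras}\label{sec:cluster}

In this section, we give a criterion for an open torus to be a cluster
torus, and we compare cluster structures that share a torus.

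\subsection{Factorial cluster varieties}

Let \(\bs=((x_k)_{k\in K},\widetilde B,K_\ex)\) be a seed, where
\(\widetilde B=(b_{jk})\) has skew-symmetric principal part. Write
\(Q(\bs)\) for the quiver of this principal part. For \(k\in K_\ex\),
put
\[
 \widehat y_k=\prod_jx_j^{b_{jk}},\qquad
 P_k=\prod_jx_j^{[b_{jk}]_+}+\prod_jx_j^{[-b_{jk}]_+},\qquad
 x_k^*=P_k/x_k .
\]
Let \(\mathcal A\) be the cluster algebra over \(\CC\), with the frozen
variables inverted.

\begin{definition}
We call \(Z=\operatorname{Spec}\mathcal A\) a \emph{factorial cluster
variety} if \(\widetilde B\) has full rank and \(\mathcal A\) is a
finitely generated unique factorization domain. The \emph{cluster torus}
\(T(\bs)\) is the open subset on which all \(x_k\) are nonzero. For
\(J\subseteq K_\ex\), we denote by \(Z_J\) the open subset on which the
\(x_j\), \(j\in J\), are nonzero.
\end{definition}

If \(Z\) is a factorial cluster variety, then so is \(Z\times\Gm^b\),
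and its cluster tori are the products \(T(\bs)\times\Gm^b\).

For \(k\in K_\ex\), let \(S_k=\CC[x_j^{\pm1}\mid j\neq k]\) and
\(\mathcal A_k=\mathcal A[x_j^{-1}\mid j\neq k]\). The ring
\(\mathcal A_k\) contains \(x_k\) and \(x_k^*\). By the Laurent
phenomenon it is contained in
\(S_k[x_k^{\pm1}]\cap S_k[(x_k^*)^{\pm1}]\). Hence
\begin{equation}\label{eq:rank-one}
 \mathcal A_k=\bigoplus_{m\geq0}S_kx_k^m\ \oplus\
 \bigoplus_{m>0}S_k(x_k^*)^m .
\end{equation}
Since \(\widetilde B\) has no zero column, \(P_k\) is not a unit of
\(S_k\). Thus a Laurent monomial in the cluster belongs to
\(\mathcal A\) only if its mutable exponents are nonnegative. Every
divisor of \(1\) or of \(x_k\) in \(\mathcal A\) is a scalar multiple of
a Laurent monomial. It follows, as in \cite{GLS}, that the units of
\(\mathcal A\) are the nonzero scalar multiples of frozen Laurent
monomials, and that the mutable variables of \(\bs\) are pairwise
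non-associate primes.

The torus \(T(\mu_k\bs)\) meets the prime divisor \(\{x_k=0\}\). Hence
\(T(\bs)\) and the tori \(T(\mu_k\bs)\), \(k\in K_\ex\setminus J\),
cover \(Z_J\) outside codimension two. By normality and the Laurent
phenomenon, \(\CC[Z_J]\) is the upper cluster algebra of the seed
obtained by freezing \(J\).

\subsection{Open tori}

Let \(Z\) be a factorial cluster variety. An \emph{open torus} is an
open subset \(T\subseteq Z\) isomorphic to \(\Gm^{\dim Z}\). Since \(T\)
is affine, \(Z\setminus T\) is a union of prime divisors, which we call
the \emph{boundary divisors} of \(T\). Let \(f_1,\ldots,f_m\) be their
equations. The group \(\CC[T]^\times/\CC^\times\) is freely generated by
the \(f_i\) and the frozen variables. Therefore \(m=|K_\ex|\), and
\(\CC[T]\) is the Laurent polynomial ring in these elements.

\begin{proposition}[Exchange criterion]\label{pro:exchange}
Let \(T'\) be an open torus that has at least \(|K_\ex|-1\) boundary
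divisors in common with \(T(\bs)\). Then \(T'=T(\bs)\), or
\(T'=T(\mu_k\bs)\) for some \(k\in K_\ex\).
\end{proposition}

\begin{proof}
We may assume that \(K_\ex\neq\varnothing\), and that the boundary
divisors of \(T'\) have equations \(x_j\), \(j\in K_\ex\setminus\{k\}\),
and \(f\). Then
\[
 \mathcal A_k[f^{-1}]=\CC[T']=S_k[f^{\pm1}].
\]
Let \(L\) be the fraction field of \(S_k\). By \eqref{eq:rank-one},
tensoring with \(L\) gives \(L[x_k^{\pm1}][f^{-1}]=L[f^{\pm1}]\). The
element \(x_k\) is a unit of this ring, so \(x_k=cf^m\) with
\(c\in L^\times\) and \(m\neq0\). Since \(f\in L[x_k^{\pm1}]\), this
forces \(m=\pm1\). By \eqref{eq:rank-one}, \(f\) belongs to \(S_kx_k\)
or to \(S_kx_k^*\). Now \(f\) is prime in \(\mathcal A_k\), and neither
\(x_k\) nor \(x_k^*\) is a unit there. Thus \(f\) is associate in
\(\mathcal A_k\) to one of them, which proves the assertion.
\end{proof}

\begin{definition}
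A \emph{cluster localization} is an open immersion
\(\Phi\colon Z'\to Z\) of factorial cluster varieties that maps some
cluster torus \(T(\bs')\) onto a cluster torus \(T(\bs)\).
\end{definition}

The terminology is justified by the next lemma.

\begin{lemma}\label{lem:compare}
Let \(\Phi\) be a cluster localization. Then \(\Phi(Z')=Z_J\) for some
\(J\subseteq K_\ex\), and the mutable vertices of \(\bs'\) can be
labeled by \(K_\ex\setminus J\) so that the following hold for every
\(k\in K_\ex\setminus J\).
\begin{enumerate}
\item \(\Phi^*x_k\) is a unit multiple of \(x'_k\).
\item \(\Phi^*\widehat y_k=(\widehat y'_k)^{\epsilon_k}\), where the
sign \(\epsilon_k\) is constant on each connected component of
\(Q(\bs')\).
\item \(\Phi\) maps \(T(\mu_k\bs')\) onto \(T(\mu_k\bs)\).
\end{enumerate}
In particular, \(Q(\bs')\) is, up to reversal, the full subquiver of
\(Q(\bs)\) on \(K_\ex\setminus J\), and \(\Phi\) maps every cluster
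torus onto a cluster torus.
\end{lemma}

\begin{proof}
Identify \(Z'\) with its image. It is affine and contains \(T(\bs)\), so
its complement is a union of boundary divisors of \(T(\bs)\). Thus
\(Z'=Z_J\). The remaining boundary divisors are those of \(T(\bs')\) in
\(Z'\), which gives the labeling and~(1).

The rings \(S_k\) and \(\mathcal A_k\) are now the same for the two
seeds. By \eqref{eq:rank-one}, we have
\(S_k\cap x_k\mathcal A_k=P_kS_k\). Hence \(P_k\) and \(P'_k\) differ by
a unit of \(S_k\), which proves~(3). It also gives
\(1+\widehat y_k=u(1+\widehat y'_k)\) with \(u\in S_k^\times\).
Comparing the two terms on each side, we obtain
\(\widehat y_k=(\widehat y'_k)^{\epsilon_k}\) with \(\epsilon_k=\pm1\).
The order of vanishing along \(\{x_j=0\}\) gives
\(b_{jk}=\epsilon_kb'_{jk}\) for \(j\in K_\ex\setminus J\). By
skew-symmetry, \(\epsilon_j=\epsilon_k\) whenever \(b'_{jk}\neq0\). This
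proves~(2). The last assertion follows from~(3) by induction along a
mutation sequence.
\end{proof}

\section{Legendrian fronts and sheaves}\label{sec:fronts}

In this section, we recall fronts, rulings, and the local description of
sheaves with singular support on a Legendrian link.

\subsection{Fronts and cobordisms}

A \emph{front} \(F\) is a generic front projection of a Legendrian link
in the standard contact \(\mathbb R^3\), with two additional data. The
first is a Maslov potential \(\mu\), an integer-valued function on the
strands that is larger by one on the upper branch of each cusp. The
second is a finite set \(P\) of base points, meeting every component.

The cusps, crossings, and base points are the \emph{events} of \(F\).
We assume that they have distinct \(x\)-coordinates. A \emph{slice} is a
vertical line between two consecutive events, or beyond the first or
last event. The strands on a slice are numbered from bottom to top. A
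crossing has \emph{degree zero} if its two strands have the same
potential.

A generic Legendrian isotopy is a composition of the following
\emph{moves}, each supported in a vertical strip containing no other
events.
\begin{enumerate}
\item[(M1)] A Legendrian Reidemeister move of type I, II, or III.
\item[(M2)] A change involving only two consecutive events. Either they
exchange their \(x\)-coordinates, or one is a base point and passes
through the other.
\end{enumerate}

Suppose that adjacent strands \(i\) and \(i+1\) satisfy
\(\mu(i+1)=\mu(i)+1\), and that the upper one carries a base point
\(p\). The \emph{pinch} at \(p\) replaces these strands, near \(p\), by a
right cusp followed by a left cusp. It replaces \(p\) by two base
points, one on the upper branch of each new cusp.

A \emph{decomposable cobordism} from \(\Lambda_-\) to \(\Lambda_+\) is a
sequence of moves, pinches, and additions of base points that transforms
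a front of \(\Lambda_+\) into a front of \(\Lambda_-\) placed side by
side with some standard unknots. Such sequences describe the
decomposable exact Lagrangian cobordisms of Maslov class zero
\cite{EHK}, with all minima placed at the bottom. If \(\Lambda_-\) is
empty, we speak of a \emph{decomposable filling}.

\subsection{Normal rulings}

A \emph{state} on a slice is a fixed-point-free involution \(\pi\) of
its strands such that \(\mu(i)=\mu(\pi(i))+1\) whenever \(i>\pi(i)\).
Two pairs of a state are \emph{disjoint}, \emph{nested}, or
\emph{interlaced} according to the position of the intervals they span.
Write \(s_i\) for the transposition of \(i\) and \(i+1\).

\begin{definition}\label{def:ruling}
A \emph{ruling} \(R\) of \(F\) is a choice of a state on every slice,
subject to the following rules.
\begin{enumerate}
\item The state does not change at a base point. At a cusp the two
branches are paired, and the other pairs do not change.
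\item At a crossing of strands \(i\) and \(i+1\), the state \(\pi\) on
the left satisfies \(\pi(i)\neq i+1\), and the state on the right is
\(s_i\pi s_i\) or \(\pi\). In the second case the crossing is a
\emph{switch}. A switch must have degree zero, and the pairs containing
\(i\) and \(i+1\) must be disjoint or nested.
\end{enumerate}
We put
\[
 s(R)=\#\{\text{switches}\}+\#P-\#\{\text{right cusps}\}.
\]
\end{definition}

These are the usual graded normal rulings. Following one pair from its
left cusp to its right cusp, we obtain an \emph{eye} of the ruling. Each
switch lies on two distinct eyes.

\begin{theorem}[Chekanov--Pushkar \cite{CP}]\label{thm:CP}
For every integer \(N\), the number of rulings \(R\) with \(s(R)=N\) is
unchanged by the moves \textup{(M1)} and \textup{(M2)}.
\end{theorem}

The following elementary bound is the reason why one mutation suffices
for each move.

\begin{lemma}\label{lem:two}
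Let \(F\) and \(F'\) differ by a move. For at least one of the two
fronts, any choice of states on the slices outside the strip of the move
extends to at most two rulings.
\end{lemma}

\begin{proof}
For a Reidemeister move of type I or II, take the front with no crossing
in the strip. The extension is then unique if it exists. For a move
(M2), there is only one inner slice. Its state is determined by the
state on the left and by whether the first event is a switch.

Consider a move of type III, with crossings \(s,t,s\), where \(s\) and
\(t\) generate the symmetric group on three adjacent positions. Each two
of the three strands cross once. If their potentials are not all equal,
then at most one crossing has degree zero, so there are at most two
extensions.

Suppose that the three potentials are equal. Then the state \(\pi\) on
the left pairs each of the three positions with a position outside them.
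The state on the right is \(w\pi w^{-1}\), where \(w\) is the product of
the transpositions at the crossings that are not switches. This state
determines \(w\), because it pairs \(\pi(j)\) with \(w(j)\) for each of
the three positions \(j\). Finally, every permutation of three letters
is the product of at most two of the eight subwords of \((s,t,s)\).
\end{proof}

\subsection{Decorated sheaves}

Let \(A\) be a commutative \(\CC\)-algebra. To a slice with \(m\)
strands we attach the graded free \(A\)-module with basis
\(e_1,\ldots,e_m\), where \(\deg e_i=\mu(i)\). A \emph{Morse
differential} is a differential \(d\) of degree \(-1\) with
\(de_i\in\sum_{j<i}Ae_j\). Let \(U\) be the group of degree-preserving
automorphisms \(u\) with \(ue_i\in e_i+\sum_{j<i}Ae_j\). We write
\(\partial\) for the differential \(e_{i+1}\mapsto e_i\) on the two
branches of a cusp.

\begin{definition}\label{def:MCS}
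A \emph{Morse complex sequence} over \(A\) assigns a Morse differential
to every slice and an element \(u\in U\) to every event. Let \(d_-\) and
\(d_+\) be the differentials on the left and right of the event, and put
\(d=ud_-u^{-1}\). We require the following.
\begin{enumerate}
\item At a left cusp, \(d_+=d\oplus\partial\). At a right cusp,
\(d=d_+\oplus\partial\).
\item At a crossing of strands \(i\) and \(i+1\), the coefficient of
\(e_i\) in \(de_{i+1}\) vanishes, and \(d_+=s_ids_i\).
\item At a base point \(p\) on strand \(i\), the differential \(d_+\) is
obtained from \(d\) by rescaling \(e_i\) by an element
\(t_p\in A^\times\), which is part of the data.
\end{enumerate}
\end{definition}

All the complexes in such a sequence are acyclic.

A \emph{decorated sheaf} on \(F\) over \(A\) is a compactly supported
constructible complex of sheaves of \(A\)-modules on the plane, with
singular support on the Legendrian link, together with a decoration. The
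decoration identifies the microstalk with \(A\), placed in the degree
prescribed by \(\mu\), along every arc of the complement of \(P\) in the
link. Let \(\fM(F)(A)\) be the set of isomorphism classes of decorated
sheaves. We use two standard facts about the functor \(\fM(F)\).

\begin{proposition}[{\cite[Sections~3 and~5]{STZ},
\cite[Section~7]{NRSSZ}}]\label{pro:local}
The restriction of a decorated sheaf to a slice is a filtered complex
whose graded pieces are the microstalks. It is represented by a Morse
differential, which is unique up to conjugation by \(U\). Near a cusp, a
sheaf is a filtered complex whose subquotient on the two branches is
acyclic. Near a crossing, it is a filtered complex together with a
splitting of the subquotient on the two crossing strands.

Every Morse complex sequence over \(A\) defines a decorated sheaf,
compatibly with base change. This sheaf has the given restrictions to
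the slices, and its two trivializations at \(p\in P\) differ by \(t_p\).
Over \(\CC\), every decorated sheaf arises in this way.
\end{proposition}

\begin{theorem}[{\cite{GKS}, \cite[Sections~4 and~5]{STZ}}]
\label{thm:GKS}
A move from \(F\) to \(F'\) induces an isomorphism of functors
\(\fM(F)\cong\fM(F')\). It does not change the restrictions to the
slices outside the strip of the move.
\end{theorem}

The second assertion holds because the equivalence is given by a sheaf
on the trace of the isotopy, and this trace is constant outside the
strip.

We also need the effect of the two remaining operations. The coefficient
\(c\) of \(e_i\) in \(de_{i+1}\) is invariant under conjugation by
\(U\). It therefore defines a function on \(\fM(F)\).

\begin{lemma}\label{lem:pinch}
Adding a base point replaces \(\fM(F)\) by \(\fM(F)\times\Gm\). If
\(F_-\) is obtained from \(F\) by pinching strands \(i\) and \(i+1\),
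then \(\fM(F_-)\) is the open subfunctor of \(\fM(F)\) on which \(c\) is
invertible. This identification does not change the restrictions to the
slices away from the pinch.
\end{lemma}

\begin{proof}
A new base point divides one arc into two. The extra datum is the ratio
of their trivializations.

A filtered complex with \(c\) invertible is the direct sum of a filtered
complex \(C'\) on the other strands and an acyclic complex on the
strands \(i\) and \(i+1\). No other filtration step lies between these
two strands, so the derived Hom complexes between the two summands
vanish. The filtered complex is thus equivalent to a pair \((C',L)\),
where \(L\) is the microstalk of the lower strand. By
Proposition~\ref{pro:local}, a sheaf near the two new cusps of \(F_-\)
is a triple \((C',L_1,L_2)\), with one microstalk for each cusp.

Hence a sheaf on \(F\) with \(c\) invertible is the same as a sheaf on
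\(F_-\) with an isomorphism \(L_1\cong L_2\). Choosing this isomorphism
and trivializing the lower strand amounts to trivializing both \(L_1\)
and \(L_2\). On both fronts, the two upper strands beyond the base
points are trivialized separately. The decorations therefore correspond.
\end{proof}

\section{Braid varieties}\label{sec:braid}

In this section, we realize each braid variety by a front and identify
the torus of its right inductive weave.

Let \(E_{\mathrm{st}}\) be the standard flag in \(\CC^n\). Write
\(E\xrightarrow{w}E'\) if two flags are in relative position \(w\). Then
\[
 X(\beta)=\bigl\{E_{\mathrm{st}}=E_0\xrightarrow{s_{i_1}}E_1
 \xrightarrow{s_{i_2}}\cdots\xrightarrow{s_{i_r}}E_r
 =w_0E_{\mathrm{st}}\bigr\}.
\]

\begin{theorem}[{\cite{CGGLSS}; see also \cite{GLSB,CGGSSS}}]
\label{thm:braid}
The variety \(X(\beta)\) is a smooth factorial cluster variety of
dimension \(r-\ell(w_0)\). The cluster torus of the right inductive
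weave is
\[
 T_\beta=\bigl\{E_0\xrightarrow{\delta(i_1,\ldots,i_k)}E_k
 \text{ for all }k\bigr\}.
\]
\end{theorem}

We define a front \(F(\beta)\) from left to right. Begin with \(n\) left
cusps, one above another, whose lower branches have potential \(0\) and
whose upper branches have potential \(1\). Move the \(n\) upper branches
above the \(n\) lower branches, keeping the order within each group.
Next, draw \(\beta\) on the upper strands and put one base point on each
lower strand. End with \(n\) nested right cusps. We denote the resulting
Legendrian link by \(\Lambda(\beta)\). It is the usual \((-1)\)-closure
attached to \(X(\beta)\), and the following identification is well
known; see \cite{STZ,CGGS}.

\begin{proposition}\label{pro:standard}
There is an isomorphism \(\fM(F(\beta))\cong X(\beta)\). Under it,
\(T_\beta\) is the locus where, for every \(k\), the flag defined by the
lower strands and the \(k\)-th flag defined by the upper strands are in
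relative position \(\delta(i_1,\ldots,i_k)\).
\end{proposition}

\begin{proof}
On a slice in the middle part, the differential is an isomorphism from
the span of the upper strands to the span \(V\) of the lower strands.
The lower strands define a flag \(E\) in \(V\), and the upper strands
define a second flag. By Proposition~\ref{pro:local}, a sheaf on the
middle part is thus a flag \(E\) together with a chain
\(E_0\xrightarrow{s_{i_1}}\cdots\xrightarrow{s_{i_r}}E_r\). It extends
over the nested right cusps if and only if \(E_r\) is opposite to \(E\),
and the extension is unique.

Read the left part from right to left. At each crossing, the upper
strand has potential \(1\) and the lower strand has potential \(0\). A
splitting exists exactly when the corresponding coefficient of \(d\)
vanishes, and it is then unique. These conditions, together with those
at the left cusps, say that \(E_0=E\).

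Each arc between base points contains exactly one left cusp. A
decoration is therefore a trivialization of the graded pieces of \(E\).
There is a unique isomorphism \(V\cong A^n\) that takes the decorated
flag \(E\) to the standard decorated flag and \(E_r\) to
\(w_0E_{\mathrm{st}}\). This gives the isomorphism, and the second
assertion follows from Theorem~\ref{thm:braid}.
\end{proof}

\section{Ruling tori}\label{sec:tori}

In this section, we parametrize the ruling strata of an arbitrary front.
For augmentation varieties, such a parametrization is given in
\cite{HR}. We include a proof because we also need the torus coordinates
to be invariants of the decorated sheaf.

\subsection{Normal forms}

Let \(\pi\) be a state, and let \(b\) assign a nonzero scalar to each of
its pairs. Define \(d_{\pi,b}\) by
\[
 e_i\longmapsto b_{\{i,\pi(i)\}}\,e_{\pi(i)}\quad(i>\pi(i)),\qquad
 e_i\longmapsto0\quad(i<\pi(i)).
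\]

\begin{lemma}[{\cite{Bar,PT}}]\label{lem:normal}
Every acyclic Morse differential over \(\CC\) is conjugate under \(U\)
to exactly one \(d_{\pi,b}\).
\end{lemma}

We call \(\pi\) the \emph{state} and \(b\) the \emph{Bruhat numbers} of
the differential. They can be read off as follows. If \(i\) is the upper
end of a pair, then \(\pi(i)\) is the least \(j\) for which some
\(v\in e_i+\langle e_1,\ldots,e_{i-1}\rangle\) satisfies
\(dv\in\langle e_1,\ldots,e_j\rangle\). The Bruhat number is the
coefficient of \(e_j\) in \(dv\). In particular, the function \(c\) of
Lemma~\ref{lem:pinch} is nonzero exactly when \(\pi(i)=i+1\).

\begin{lemma}\label{lem:crossing}
Suppose that \(\mu(i)=\mu(i+1)\). For \(z\in\CC\), replace
\((e_i,e_{i+1})\) by the ordered pair
\[
 (f_i,f_{i+1})=(e_{i+1}+ze_i,\ e_i),
\]
and write \(d_{\pi,b}\) in the new basis.
\begin{enumerate}
\item If \(z=0\), or if the pairs containing \(i\) and \(i+1\) are
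interlaced, then the new state is \(s_i\pi s_i\) and the Bruhat numbers
are unchanged.
\item Otherwise the new state is \(\pi\). The Bruhat numbers of these
two pairs are multiplied by factors of the form \(\pm z^{\pm1}\), and
the others are unchanged.
\end{enumerate}
The change of basis to normal form can be chosen to be polynomial in
\(z\) and \(b^{\pm1}\) in case \textup{(1)}, and in \(z^{\pm1}\) and
\(b^{\pm1}\) in case \textup{(2)}.
\end{lemma}

\begin{proof}
Put \(j=\pi(i)\) and \(j'=\pi(i+1)\), and let \(\lambda\) and
\(\lambda'\) be the Bruhat numbers of the two pairs. The case \(z=0\) is
clear. When \(z\neq0\), put
\(g=f_{i+1}-z^{-1}f_i=-z^{-1}e_{i+1}\).

Suppose first that \(j,j'<i\). Then \(df_i=\lambda'e_{j'}+z\lambda e_j\)
and \(df_{i+1}=\lambda e_j\). If \(j<j'\), the pairs are interlaced, and
it suffices to replace \(e_{j'}\) by
\(e_{j'}+(z\lambda/\lambda')e_j\). If \(j'<j\), they are nested, and
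\[
 df_i=z\lambda\Bigl(e_j+\frac{\lambda'}{z\lambda}e_{j'}\Bigr),\qquad
 dg=-\frac{\lambda'}{z}\,e_{j'} .
\]

Suppose next that \(j,j'>i+1\). Then \(de_j=\lambda f_{i+1}\) and
\(de_{j'}=\lambda'(f_i-zf_{i+1})\). If \(j<j'\), the pairs are
interlaced, and it suffices to replace \(e_{j'}\) by
\(e_{j'}+(z\lambda'/\lambda)e_j\). If \(j'<j\), they are nested, and
\[
 de_{j'}=-z\lambda'g,\qquad
 d\Bigl(e_j+\frac{\lambda}{z\lambda'}e_{j'}\Bigr)=\frac{\lambda}{z}\,f_i .
\]

If \(j<i\) and \(j'>i+1\), the pairs are disjoint, and
\(df_i=z\lambda e_j\), \(de_{j'}=-z\lambda'g\). Finally, if \(j'<i\) and
\(j>i+1\), the pairs are interlaced, and \(df_i=\lambda'e_{j'}\),
\(de_j=\lambda f_{i+1}\) is already in normal form.
\end{proof}

\subsection{Parametrization of the strata}

By Proposition~\ref{pro:local} and Lemma~\ref{lem:normal}, a point of
\(\fM(F)(\CC)\) has a well-defined state and well-defined Bruhat numbers
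on every slice. For a ruling \(R\), let \(\fM_R\) be the set of points
whose states are those of \(R\).

\begin{proposition}\label{pro:strata}
The set \(\fM(F)(\CC)\) is the disjoint union of the sets \(\fM_R\). For
every ruling \(R\), there are a variety \(\mathbb T_R\cong\Gm^{s(R)}\)
and a morphism
\[
 \phi_R\colon\mathbb T_R\times\mathbb A^m\longrightarrow\fM(F)
\]
with image \(\fM_R\), such that
\(\phi_R(\tau,v)=\phi_R(\tau',v')\) implies \(\tau=\tau'\).
\end{proposition}

\begin{proof}
We list all Morse complex sequences from left to right. For the moment,
we relax the condition at a right cusp to
\(d=d_+\oplus\lambda\partial\), with an arbitrary \(\lambda\neq0\).

Suppose that the partial sequences with given states, up to some slice,
have been listed by a family over the product of a torus and an affine
space. Suppose also that the last differential is
\(g\,d_{\pi,b}\,g^{-1}\), where \(g\) is a morphism to \(U\) and the
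entries of \(b\) are signed monomials in the torus coordinates. Replacing
the element \(u\) of the next event by \(ug\), we may write
\(d=u\,d_{\pi,b}\,u^{-1}\).

\smallskip
\noindent\emph{Left cusps and base points.}
The element \(u\) is arbitrary and contributes affine parameters. A left
cusp creates a pair with Bruhat number \(1\). A base point \(p\)
contributes the torus coordinate \(t_p\) and multiplies one Bruhat
number by \(t_p^{\pm1}\).

\smallskip
\noindent\emph{Crossings.}
The sequence can be continued exactly when \(\pi(i)\neq i+1\). Write
\(u=u'h\), where the coefficient of \(e_i\) in \(u'e_{i+1}\) is zero,
and \(h\) is the elementary matrix with \(he_{i+1}=e_{i+1}-ze_i\). If
the crossing does not have degree zero, then \(z=0\). The element
\(s_iu's_i\) belongs to the group \(U\) of the next slice. Thus \(u'\)
contributes affine parameters, and \(d_+\) is conjugate to the
differential considered in Lemma~\ref{lem:crossing}. The possible new
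states are exactly those allowed by Definition~\ref{def:ruling}. For a
switch, \(z\) is a torus coordinate. Otherwise \(z\) is either zero or
an affine parameter.

\smallskip
\noindent\emph{Right cusps.}
The sequence can be continued exactly when the two branches are paired.
Then \(d_{\pi,b}=d_{\pi',b'}\oplus\lambda\partial\), where \(\lambda\)
is the Bruhat number of this pair. If \(d\) has the required form, then
Lemma~\ref{lem:normal} gives \(d_+=g'd_{\pi',b'}g'^{-1}\) with \(g'\) in
the group \(U\) of the next slice. Hence \(u=(g'\oplus1)k\), where
\(k\in U\) commutes with \(d_{\pi,b}\). Conversely, every such pair
\((g',k)\) is allowed. The elements \(k-1\) form a vector space, and
conjugation by a diagonal matrix with monomial entries identifies it
with the corresponding space for \(b=1\). Thus \(g'\) and \(k\)
contribute affine parameters.

\smallskip
In each case the inductive hypothesis is preserved. The states of a
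sequence therefore form a ruling. The relaxed sequences with ruling
\(R\) are listed by the product of an affine space and a torus, whose
coordinates are the \(t_p\) and one coordinate \(z\) for each switch.

It remains to impose \(\lambda=1\) at the right cusps. This gives one
equation for each eye:
\begin{equation}\label{eq:eye}
 \prod_{p\text{ on the eye}}t_p^{\pm1}
 \prod_{\text{switches on the eye}}z^{\pm1}=\pm1 .
\end{equation}
Let \(\mathbb T_R\) be the variety of solutions. Form the graph whose
vertices are the eyes and whose edges are the switches. Each connected
component of this graph covers a union of components of the link, and so
contains a base point. In each connected component, choose a spanning
tree rooted at an eye with a base point. Solve \eqref{eq:eye} from the
leaves toward the root, using for each eye the switch leading toward the
root, and for the root the chosen base point. This eliminates one
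coordinate for each eye, so \(\mathbb T_R\cong\Gm^{s(R)}\).

Proposition~\ref{pro:local} now gives \(\phi_R\) and shows that its
image is \(\fM_R\). Each \(t_p\) is an invariant of the decorated sheaf.
So is the coordinate \(z\) of each switch, because by
Lemma~\ref{lem:crossing} it is determined by the Bruhat numbers on the
two adjacent slices. This proves the last assertion.
\end{proof}

\begin{corollary}\label{cor:open}
Suppose that \(\fM(F)\) is an open subscheme of a factorial cluster
variety \(Z\). Then every \(\fM_R\) is irreducible. If \(s(R)=\dim Z\),
then \(\fM_R\) is an open torus of \(Z\).
\end{corollary}

\begin{proof}
The first assertion follows from Proposition~\ref{pro:strata}. For the
second, put \(\sigma(\tau)=\phi_R(\tau,0)\). This is an injective
morphism between irreducible complex varieties of the same dimension,
and \(Z\) is normal. By Zariski's main theorem, \(\sigma\) is an open
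immersion.

The set of \((\tau,v)\) with
\(\phi_R(\tau,v)\in\sigma(\mathbb T_R)\) is open and nonempty. On this
set \(\phi_R(\tau,v)=\sigma(\tau)\), by the last assertion of
Proposition~\ref{pro:strata}. Since \(Z\) is separated, this equality
holds everywhere. Hence \(\fM_R=\sigma(\mathbb T_R)\).
\end{proof}

\section{Invariance of cluster structures}\label{sec:invariance}

In this section, we follow the open ruling stratum through moves and
pinches, and we prove the main theorem.

\subsection{A single move}

\begin{proposition}\label{pro:move}
Suppose that \(\fM(F)\) is an open subscheme of a factorial cluster
variety \(Z\), and that \(F\) has a ruling \(R\) with \(s(R)=\dim Z\)
and \(\fM_R=T(\bs)\). Let \(F'\) be obtained from \(F\) by a move, and
identify \(\fM(F')\) with \(\fM(F)\). Then \(F'\) has a ruling \(R'\)
with \(s(R')=\dim Z\), and \(\fM_{R'}\) is either \(T(\bs)\) or
\(T(\mu_k\bs)\) for some \(k\).
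\end{proposition}

\begin{proof}
The ruling \(R'\) exists by Theorem~\ref{thm:CP}. By
Corollary~\ref{cor:open}, \(T'=\fM_{R'}\) is an open torus. It meets
\(T=\fM_R\), because \(Z\) is irreducible. Applying
Theorem~\ref{thm:GKS} to a common point, we see that \(R\) and \(R'\)
have the same states outside the strip of the move.

We claim that \(T\) and \(T'\) have at least \(|K_\ex|-1\) boundary
divisors in common. Each has exactly \(|K_\ex|\) boundary divisors, so
the claim is symmetric in the two fronts. We may therefore assume that
the bound of Lemma~\ref{lem:two} holds for \(F\). Then there is at most
one ruling \(R_1\neq R\) of \(F\) with the same states as \(R\) outside
the strip. Every point of \(T'\) has these states, and hence
\[
 T'\setminus T\subseteq\fM_{R_1},
\]
where the right-hand side is empty if \(R_1\) does not exist.

The set \(\fM_{R_1}\) is irreducible and disjoint from \(T\), so it lies
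in one boundary divisor \(D_1\) of \(T\). If a boundary divisor \(D\) of
\(T\) meets \(T'\), then \(D\cap T'\) is dense in \(D\) and contained in
\(D_1\). Thus \(D=D_1\). Every other boundary divisor of \(T\) is
disjoint from \(T'\), and is therefore a boundary divisor of \(T'\).
This proves the claim, and Proposition~\ref{pro:exchange} completes the
proof.
\end{proof}

\begin{example}
Consider the front of the Hopf link consisting of two nested eyes, with
one crossing on the two upper strands and one on the two lower strands.
A sheaf is given by four lines in a plane. The lower strands give
\(E_0\neq E_1\), the upper strands give \(E'_0\neq E'_1\), and the cusps
require \(E_0\neq E'_0\) and \(E_1\neq E'_1\). If the upper crossing
comes first, the open stratum is \(\{E_0\neq E'_1\}\). If the lower
crossing comes first, it is \(\{E_1\neq E'_0\}\). The move exchanging
the two crossings is thus the mutation given by the three-term Pl\"ucker
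relation.
\end{example}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let \(F\) be obtained from \(F(\beta)\) by a sequence of moves, pinches,
and \(b\) additions of base points. Put \(Z=X(\beta)\times\Gm^b\), so
that \(\fM(F)\) is an open subscheme of \(Z\). Suppose that \(\fM(F)\)
is nonempty. Then the following hold.
\begin{enumerate}
\item The front \(F\) has a unique ruling \(R\) with \(s(R)=\dim Z\).
\item The stratum \(\fM_R\) is the cluster torus of a seed \(\bs\). This
seed is obtained from the seed of the right inductive weave by at most
one mutation for each move.
\item One has \(\fM(F)=Z_J\) for a set \(J\) of mutable vertices of
\(\bs\).
\end{enumerate}
In particular, \(\CC[\fM(F)]\) is the upper cluster algebra of the seed
obtained from \(\bs\) by freezing \(J\).
\end{theorem}

\begin{proof}
The embedding in \(Z\) is given by Proposition~\ref{pro:standard},
Theorem~\ref{thm:GKS}, and Lemma~\ref{lem:pinch}. The moduli spaces of
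all intermediate fronts are nonempty as well. Uniqueness in~(1) follows
from Corollary~\ref{cor:open}, since distinct strata are disjoint. We
prove the other assertions by induction on the length of the sequence.

For \(F(\beta)\), a state in the middle part is the relative position of
the two flags, and the states in the two end parts are forced. By
Proposition~\ref{pro:standard}, \(T_\beta\) is therefore a ruling
stratum. The switches of its ruling are the letters that do not lengthen
the Demazure product. There are \(r-\ell(w_0)\) of them, and there are
\(n\) base points and \(n\) right cusps. Thus \(s(R)=\dim X(\beta)\),
and the theorem holds with \(J=\varnothing\).

Adding a base point increases \(s(R)\) by one and multiplies \(Z\),
\(\fM(F)\), and \(\fM_R\) by \(\Gm\).

For a move, apply Proposition~\ref{pro:move}. If a mutation at \(k\)
occurs, then \(k\notin J\), because the new torus lies in \(Z_J\) and
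meets \(\{x_k=0\}\). Hence (3) still holds for the new seed.

Finally, let \(F_-\) be obtained from \(F\) by a pinch. By
Lemma~\ref{lem:pinch}, \(\fM(F_-)\) is the subset \(\{c\neq0\}\) of
\(Z_J\). It is open and nonempty, so it meets \(\fM_R\). Therefore \(R\)
pairs the two pinched strands, and \(c\) has no zero on
\(\fM_R=T(\bs)\). The ruling \(R\) induces a ruling \(R_-\) of \(F_-\)
with the same stratum. We have \(s(R_-)=s(R)\), because the pinch adds
one base point and one right cusp. The zero set of \(c\) in \(Z_J\) is a
divisor disjoint from \(T(\bs)\), and so it is a union of divisors
\(\{x_k=0\}\). Hence \(\fM(F_-)=Z_{J'}\) for some \(J'\supseteq J\).

The last assertion was observed in Section~\ref{sec:cluster}.
\end{proof}

To obtain Theorem~\ref{thm:intro-main}, apply this to the front at the
bottom of the cobordism. The moduli space of fronts placed side by side
is the product of their moduli spaces. A standard unknot with \(m\) base
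points contributes the factor \(\Gm^{m-1}\), by
Proposition~\ref{pro:standard} for \(n=1\) and Lemma~\ref{lem:pinch}.

\subsection{Isotopies, cobordisms, and fillings}

\begin{theorem}\label{thm:cobordism}
A decomposable cobordism from \(\Lambda(\beta')\) to \(\Lambda(\beta)\)
induces a cluster localization
\[
 \Phi\colon X(\beta')\times\Gm^a\longrightarrow X(\beta)\times\Gm^b .
\]
Thus \(Q(\beta')\) is, up to reversal, a full subquiver of a quiver
mutation equivalent to \(Q(\beta)\). If the cobordism is a Legendrian
isotopy, then \(\Phi\) is an isomorphism, it identifies the cluster tori
and, up to units, the cluster variables, and \(Q(\beta')\) is mutation
equivalent to \(Q(\beta)\) up to reversal.
\end{theorem}

\begin{proof}
The cobordism transforms \(F(\beta)\) into a front \(F\) consisting of
\(F(\beta')\) and some standard unknots, except for the positions of the
base points. Add the standard base points of \(F(\beta')\) to those
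already present. Then \(\fM(F)=X(\beta')\times\Gm^a\) for some \(a\),
and Theorem~\ref{thm:main} gives an open immersion \(\Phi\).

The subset \(T_{\beta'}\times\Gm^a\) is an open ruling stratum of \(F\).
There is only one open stratum, so it is the stratum \(\fM_R\) of
Theorem~\ref{thm:main}. Hence \(\Phi\) maps it onto a cluster torus and
is a cluster localization. If there are no pinches, then \(\Phi\) is an
isomorphism and \(J=\varnothing\). The remaining assertions follow from
Lemma~\ref{lem:compare}.
\end{proof}

A decomposable filling transforms \(F(\beta)\) into a union of standard
unknots, whose moduli space is a torus. The image of this torus in
\(X(\beta)\) is the \emph{chart} of the filling.

\begin{corollary}\label{cor:filling}
The chart of every decomposable filling of \(\Lambda(\beta)\) is a
cluster torus. Its boundary divisors are cut out by the classes of
pairwise strongly commuting real simple modules in
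\(\mathscr D_{\mathbb D}(\beta)\), which form the mutable part of a
monoidal seed.
\end{corollary}

\begin{proof}
A union of standard unknots placed side by side has only one ruling.
Its whole moduli space is therefore the cluster torus of
Theorem~\ref{thm:main}. By \cite[Theorems~1.1 and~1.2]{Bi}, every seed
of \(X(\beta)\) is realized by a monoidal seed in
\(\mathscr D_{\mathbb D}(\beta)\).
\end{proof}

\section{Morsifications of plane curve singularities}
\label{sec:morsifications}

In this section, we combine Theorem~\ref{thm:cobordism} with
classification results in contact topology.

\subsection{Rainbow closures}

Let \(\gamma\) be a positive braid word on \(n\) strands. Its
\emph{rainbow closure} \(\Lambda_\gamma\) is the link whose front
consists of \(n\) nested eyes, with \(\gamma\) drawn on the upper
strands. Let \(\boldsymbol\Delta\) be a reduced word for \(w_0\). In the
left part of \(F(\boldsymbol\Delta\gamma)\), the upper branch of each
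cusp crosses both branches of every higher cusp. Reidemeister moves of
types II and III remove these crossings and nest the cusps. Hence
\(\Lambda(\boldsymbol\Delta\gamma)\) is isotopic to \(\Lambda_\gamma\).

The quiver \(Q_\gamma:=Q(\boldsymbol\Delta\gamma)\) is the mutable part
of the word quiver of \(\gamma\) \cite[Corollary~4.45]{CGGLSS}. It is
also the quiver of the plabic fence of \(\gamma\). For rainbow closures,
the hypothesis on Maslov potentials can be dropped.

\begin{lemma}\label{lem:rainbow}
Let \(\gamma\) and \(\gamma'\) be positive braid words on \(n\) and
\(n'\) strands, each containing all generators. If \(\Lambda_\gamma\)
and \(\Lambda_{\gamma'}\) are isotopic as oriented Legendrian links,
then \(Q_\gamma\) and \(Q_{\gamma'}\) are mutation equivalent up to
reversal.
\end{lemma}

\begin{proof}
The Thurston--Bennequin numbers agree, so
\(\ell(\gamma)-n=\ell(\gamma')-n'\). Transport the standard potential
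from \(\Lambda_\gamma\) to \(\Lambda_{\gamma'}\). The front of
\(\Lambda_\gamma\) has a ruling in which every crossing is a switch. By
Theorem~\ref{thm:CP}, the front of \(\Lambda_{\gamma'}\), with the
transported potential, has a ruling with \(\ell(\gamma')\) switches.
Thus all its crossings have degree zero. Since all generators occur, the
transported potential differs from the standard one by a constant. A
constant shift changes neither the rulings nor the moduli spaces, so
Theorem~\ref{thm:cobordism} applies.
\end{proof}

\begin{example}
The quiver of \(\sigma_1^m\) has type \(A_{m-1}\), and the quiver of
\((\sigma_1\sigma_2)^4\) has cluster type \(E_6\). Every connected full
subquiver of a quiver of cluster type \(A\) again has type \(A\). By
Theorem~\ref{thm:cobordism}, there is no decomposable cobordism from the
rainbow closure of the \((3,4)\) torus knot to that of the \((2,m)\)
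torus link, however large \(m\) is.
\end{example}

\subsection{Malleable divides}

A divide is \emph{malleable} if triangle moves transform it into a
scannable divide. As in \cite{FPST}, its quiver \(Q(D)\) is considered
up to reversing all arrows. We use the following facts from
\cite{FPST}, which rest on work of A'Campo and of Couture and Perron.

Let \(D\) be a malleable divide arising from a real morsification of a
plane curve singularity. Then \(Q(D)\) is connected, and there is a
positive braid word \(\gamma\) whose closure is the link of the
singularity and for which \(Q_\gamma\) is mutation equivalent to
\(Q(D)\).

The uniqueness of Legendrian representatives used in the next proof, and
its relevance to morsifications, were pointed out by Casals \cite{Cas}.

\begin{theorem}\label{thm:FPST}
Let \(D\) and \(D'\) be malleable divides arising from real
morsifications of two singularities of the same complex topological
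type. Suppose that this type is irreducible or is that of \(x^a+y^b\).
Then \(Q(D)\) and \(Q(D')\) are mutation equivalent.
\end{theorem}

\begin{proof}
Choose braid words \(\gamma\) and \(\gamma'\) as above. The link of a
singularity is not split, so each word contains all generators. The
rainbow closures \(\Lambda_\gamma\) and \(\Lambda_{\gamma'}\) have the
same oriented link type. Their components have rotation number zero, and
both attain the Bennequin bound. The quivers are connected. By
Lemma~\ref{lem:rainbow}, it therefore suffices to show that this link
type has only one Legendrian representative with these properties.

For \(x^a+y^b\) the link is a positive torus link. It has a unique
representative with maximal Thurston--Bennequin number, by \cite{EH1}
for knots and by \cite{DET} in general.

For an irreducible singularity, the link is an iterated cable \(K_m\).
Here \(K_0\) is the unknot, \(K_j\) is the cable of \(K_{j-1}\) with
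winding number \(p_j\) and slope \(a_j/p_j>0\), and
\[
 a_{j+1}/p_{j+1}>a_jp_j\qquad(j\geq1).
\]
The torus knot \(K_1\) is Legendrian simple, meaning that its Legendrian
representatives are determined by their Thurston--Bennequin and rotation
numbers \cite{EH1}. By \cite{CEM}, a cable of a Legendrian simple knot
\(K\) is Legendrian simple if its slope exceeds the ceiling of the
contact width of \(K\). This width is at most \(\overline{tb}(K)+1\)
\cite{EH2}, and \(\overline{tb}(K)+1\leq2g(K)\) by the Bennequin
inequality.

It remains to check that \(2g(K_j)\leq a_jp_j\). The genus formula for
cables gives
\[
 2g(K_j)-1=a_jp_j-\bigl(a_j-p_j(2g(K_{j-1})-1)\bigr).
\]
The integer in the outer parentheses is positive. This is clear for
\(j=1\), and for \(j>1\) it follows by induction from
\(a_j/p_j>a_{j-1}p_{j-1}\geq2g(K_{j-1})\). Hence every \(K_j\) is
Legendrian simple, and the theorem follows.
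\end{proof}

The same proof applies to any singularity whose link has a unique
Legendrian representative with maximal Thurston--Bennequin number.

\begin{thebibliography}{99}

\bibitem{ACHLLW} J.~Asplund, O.~Capovilla-Searle, J.~Hughes,
C.~Leverson, W.~Li, and A.~Wu, \emph{Decompositions of augmentation
varieties via weaves and rulings}, preprint, 2025.

\bibitem{Bar} S.~Barannikov, \emph{The framed Morse complex and its
invariants}, Adv. Soviet Math. \textbf{21} (1994).

\bibitem{Bi} Y.~Bi, \emph{Monoidal categorification and quantization of
braid varieties}, arXiv:2609.02962.

\bibitem{Cas} R.~Casals, \emph{Lagrangian skeleta and plane curve
singularities}, J. Fixed Point Theory Appl. \textbf{24} (2022).

\bibitem{CGGSSS} R.~Casals, P.~Galashin, M.~Gorsky, L.~Shen,
M.~Sherman-Bennett, and J.~Simental, \emph{Comparing cluster algebras on
braid varieties}, preprint, 2025.

\bibitem{CG} R.~Casals and H.~Gao, \emph{A Lagrangian filling for every
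cluster seed}, Invent. Math. \textbf{237} (2024).

\bibitem{CGGLSS} R.~Casals, E.~Gorsky, M.~Gorsky, I.~Le, L.~Shen, and
J.~Simental, \emph{Cluster structures on braid varieties}, J. Amer.
Math. Soc. \textbf{38} (2025).

\bibitem{CGGS} R.~Casals, E.~Gorsky, M.~Gorsky, and J.~Simental,
\emph{Algebraic weaves and braid varieties}, Amer. J. Math.
\textbf{146} (2024).

\bibitem{CW} R.~Casals and D.~Weng, \emph{Microlocal theory of
Legendrian links and cluster algebras}, Geom. Topol. \textbf{28} (2024).

\bibitem{CEM} A.~Chakraborty, J.~Etnyre, and H.~Min, \emph{Cabling
Legendrian and transverse knots}, J. Symplectic Geom. \textbf{22}
(2024).

\bibitem{CP} Yu.~Chekanov and P.~Pushkar, \emph{Combinatorics of fronts
of Legendrian links, and Arnol'd's 4-conjectures}, Russian Math. Surveys
\textbf{60} (2005).

\bibitem{DET} J.~Dalton, J.~Etnyre, and L.~Traynor, \emph{Legendrian
torus and cable links}, J. Symplectic Geom. \textbf{22} (2024).

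\bibitem{EHK} T.~Ekholm, K.~Honda, and T.~K\'alm\'an, \emph{Legendrian
knots and exact Lagrangian cobordisms}, J. Eur. Math. Soc. \textbf{18}
(2016).

\bibitem{EH1} J.~Etnyre and K.~Honda, \emph{Knots and contact geometry
I: torus knots and the figure eight knot}, J. Symplectic Geom.
\textbf{1} (2001).

\bibitem{EH2} J.~Etnyre and K.~Honda, \emph{Cabling and transverse
simplicity}, Ann. of Math. \textbf{162} (2005).

\bibitem{FPST} S.~Fomin, P.~Pylyavskyy, E.~Shustin, and D.~Thurston,
\emph{Morsifications and mutations}, J. London Math. Soc. \textbf{105}
(2022).

\bibitem{FZ} S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras I:
foundations}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem{GLSB} P.~Galashin, T.~Lam, and M.~Sherman-Bennett, \emph{Braid
variety cluster structures, II: general type}, Invent. Math. (2026).

\bibitem{GLSBS} P.~Galashin, T.~Lam, M.~Sherman-Bennett, and D.~Speyer,
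\emph{Braid variety cluster structures, I: 3D plabic graphs}, preprint,
2022.

\bibitem{GSW} H.~Gao, L.~Shen, and D.~Weng, \emph{Augmentations,
fillings, and clusters}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem{GLS} C.~Geiss, B.~Leclerc, and J.~Schr\"oer, \emph{Factorial
cluster algebras}, Doc. Math. \textbf{18} (2013).

\bibitem{GKS} S.~Guillermou, M.~Kashiwara, and P.~Schapira, \emph{Sheaf
quantization of Hamiltonian isotopies and applications to
nondisplaceability problems}, Duke Math. J. \textbf{161} (2012).

\bibitem{HR} M.~Henry and D.~Rutherford, \emph{Ruling polynomials and
augmentations over finite fields}, J. Topol. \textbf{8} (2015).

\bibitem{Hughes} J.~Hughes, \emph{Legendrian loops and cluster modular
groups}, preprint, 2024.

\bibitem{NRSSZ} L.~Ng, D.~Rutherford, V.~Shende, S.~Sivek, and
E.~Zaslow, \emph{Augmentations are sheaves}, Geom. Topol. \textbf{24}
(2020).

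\bibitem{PT} P.~Pushkar and M.~Temkin, \emph{Bruhat numbers of a strong
Morse function}, Int. Math. Res. Not. (2023).

\bibitem{STWZ} V.~Shende, D.~Treumann, H.~Williams, and E.~Zaslow,
\emph{Cluster varieties from Legendrian knots}, Duke Math. J.
\textbf{168} (2019).

\bibitem{STZ} V.~Shende, D.~Treumann, and E.~Zaslow, \emph{Legendrian
knots and constructible sheaves}, Invent. Math. \textbf{207} (2017).

\end{thebibliography}

\end{document}
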